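\documentclass[oneside,english]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{The typical number of Nash equilibria of a random game}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McLennan and Berg showed that a two-player game with $N$ strategies per player and independent Gaussian payoffs has $e^{(0.2816\ldots+o(1))N}$ Nash equilibria on average. Berg predicted by the replica method that a typical game also has exponentially many. We prove this prediction, for any fixed number of players. For two players we also show that the number of equilibria with supports of size $k$ is
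\[
\big((\pi+o(1))\log(N/k)\big)^{k}
\]
with high probability, whenever $(\log N)^{20}\le k=o(N)$, and that the total number of equilibria is typically smaller than its mean by an exponential factor. The lower bounds come from a Kac--Rice second moment estimate for pairs of equilibria with high overlap, which is used along a martingale that reveals the payoffs gradually.
\end{abstract}

\maketitle

\section{Introduction}

The Gaussian random game with $r\ge2$ players and $N$ pure strategies per player is obtained by drawing all $rN^{r}$ payoffs independently from the standard normal law. For $r=2$ it is a pair $(A,B)$ of independent $N\times N$ matrices with i.i.d.\ standard normal entries. A Nash equilibrium is then a pair of probability vectors $(x,y)$ such that
\begin{equation}\label{eq:nash}
x_i>0\ \Longrightarrow\ (Ay)_i=\max_{i'}(Ay)_{i'},\qquad
y_j>0\ \Longrightarrow\ (B^{T}x)_j=\max_{j'}(B^{T}x)_{j'}.
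\end{equation}
Let $Z_N^{(r)}$ be the number of Nash equilibria of the $r$-player game, and put $Z_N=Z_N^{(2)}$. Almost surely, the two supports of any equilibrium of $(A,B)$ have the same size and determine the equilibrium (see \cite{vS02}). Let $Z_{N,k}$ be the number of equilibria whose supports have size $k$.

The means of these variables are well understood. Berg and Weigt \cite{BW} computed the growth rate of $\E Z_N$ by methods of statistical mechanics. McLennan \cite{McL} gave an integral formula for the mean number of equilibria in games of any format, and McLennan and Berg \cite{MB} proved that
\begin{equation}\label{eq:MB}
\lim_{N\to\infty}\frac1N\log\E Z_N=0.281644\ldots
\end{equation}

By Markov's inequality, \eqref{eq:MB} bounds the number of equilibria of a typical game from above. It gives no lower bound, since the mean could come from a small family of exceptional games. Berg \cite{Berg} computed the typical growth rate by the non-rigorous replica method and found it to be positive. The rigorous results on typical games that we know of concern very small supports. The number of pure equilibria is asymptotically Poisson with mean one (see \cite{RS}), and B\'ar\'any, Vempala and Vetta \cite{BVV} proved that with high probability there is an equilibrium with supports of size at most two. To our knowledge, no superpolynomial lower bound on $Z_N$ was known to hold with probability tending to one. Our main result is an exponential one.

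\begin{thm}\label{thm:main}
There is an absolute constant $c>0$ such that, for every $r\ge2$,
\[
\lim_{N\to\infty}\P\big\{Z_N^{(r)}\ge e^{cN}\big\}=1.
\]
\end{thm}

The equilibria that we find use a small positive fraction of the strategies. For two players we can count such equilibria precisely.

\begin{thm}\label{thm:sparse}
For every $\epsilon>0$ there is $\alpha_0>0$ such that, if $k=k_N$ satisfies $(\log N)^{20}\le k\le\alpha_0N$, then
\[
\lim_{N\to\infty}\P\Big\{\Big|\frac1k\log Z_{N,k}-\log\big(\pi\log(N/k)\big)\Big|\le\epsilon\Big\}=1.
\]
For large $N$ the same estimate holds with $\E Z_{N,k}$ in place of $Z_{N,k}$.
\end{thm}

Thus for $(\log N)^{20}\le k=o(N)$ the mean of $Z_{N,k}$ is its typical value up to a factor $e^{o(k)}$. For the total number of equilibria the situation is different.

\begin{thm}\label{thm:gap}
There is a constant $c'>0$ such that
\[
\lim_{N\to\infty}\P\big\{Z_N\le e^{-c'N}\,\E Z_N\big\}=1.
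\]
\end{thm}

Together, Theorems \ref{thm:main} and \ref{thm:gap} show that with high probability $\frac1N\log Z_N$ stays in a compact subinterval of $(0,0.281644\ldots)$. We do not prove that it converges, and our value of $c$ is very small.

Our approach comes from the work of Subag \cite{Sub} on the critical points of the spherical pure $p$-spin model, whose mean number had been computed in \cite{ABC}. Subag decomposed the second moment of the Kac--Rice count according to the overlap of the two points. He showed that pairs with non-negligible overlap make an exponentially small contribution, and he handled the remaining pairs through an expansion in the correlation parameter. Kivimae \cite{Kiv} carried this over to non-gradient vector fields on the sphere. We use both of Subag's steps, but we cannot conclude by Chebyshev's inequality. Mixed strategies have non-negative entries, so two typical equilibria are positively correlated, and by Theorem \ref{thm:gap} the variable $Z_N/\E Z_N$ tends to $0$.

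We therefore apply the overlap estimate while revealing the payoffs a few rows at a time. Adding constraints one by one is a familiar device for the Ising perceptron; see Talagrand \cite{Tal}, Xu \cite{Xu}, Nakajima and Sun \cite{NS}, and in particular Perkins and Xu \cite{PX}, who combine it with second moment information. The additional difficulty here is that an equilibrium solves as many \emph{equations} as it has unknowns. One unfavorable row could destroy all the candidates, and we must exclude this at each of linearly many steps.

Other recent work on random games concerns the zero-sum case \cite{CM,Zhou} and the computation of a single equilibrium \cite{CLVZ}. For the maximal number of equilibria of a non-degenerate bimatrix game see \cite{vS99,ITvS}.

Section \ref{sec:notation} fixes notation. Section \ref{sec:outline} outlines the argument and states the auxiliary results, which are proved in Sections \ref{sec:KR}--\ref{sec:convert}. Theorems \ref{thm:main} and \ref{thm:sparse} are proved in Section \ref{sec:main}, and Theorem \ref{thm:gap} in Section \ref{sec:gap}.

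\section{Notation}\label{sec:notation}

We write $\varphi$ and $\Phi$ for the standard normal density and distribution function, $|\cdot|$ for the Euclidean norm (also for cardinality and surface measure), $\one$ for an all-ones vector, and $a_-=\max\{-a,0\}$. The symbols $\chi_1,\chi_2,\ldots$ denote independent chi variables with the indicated degrees of freedom. For $S,T\subset[N]$, $A_{S,T}$ is the corresponding submatrix of $A$, and $\mathbb S_T^+$ is the set of unit vectors of $\R^N$ that are positive on $T$ and zero elsewhere. The abbreviation w.h.p.\ means with probability tending to one as $N\to\infty$.

\subsection*{Parameters}
Fix $\delta\in(0,1/100]$. Choose an integer $m$ with $(1+\log(m+1))/m\le\delta/2$, and then a large $M=M(\delta)\ge1$ as specified before \eqref{eq:sizes}. Except in Lemma \ref{lem:KR} and Section \ref{sec:gap}, we assume that
\begin{equation}\label{eq:standing}
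k\ge(\log N)^{20},\qquad L\triangleq N/k\ge L_0,
\end{equation}
where $L_0=L_0(\delta)$ is sufficiently large, and that $N$ is large. The letter $C$ stands for constants that may depend on $\delta$ but \emph{not} on $L$, $k$ or $N$. Define $t$, $\eta$, $w$ and $q_0$ by
\[
1-\Phi(t)=\frac1L,\qquad \eta=e^{-20\delta k},\qquad w=\Phi(t+\eta)-\Phi(t),\qquad q_0=\frac{100M^2}{t^2}.
\]
The usual Gaussian tail bounds and \eqref{eq:standing} give
\begin{equation}\label{eq:t}
\frac tL\le\varphi(t)\le\frac{2t}L,\qquad t^2\le2\log L\le2k^{1/20},\qquad N=e^{o(k)},\qquad w=\big(1-o(1/k)\big)\eta\varphi(t).
\end{equation}
Moreover $t^2/(2\log L)\to1$ as $L\to\infty$. In particular, $q_0$ is as small as we wish once $L_0$ is large.

\subsection*{States}
Put $n=\lfloor k/m\rfloor$. Choose $m_b\in\{m,m+1\}$, $b\le n$, with sum $k$, and partition $[N]$ into intervals $I_1,\ldots,I_n$ of lengths $\ell_b\in\{\lfloor m_bL\rfloor,\lceil m_bL\rceil\}$. Then $m_b\le2m$, $\ell_b\le3mL$ and $m_b/\ell_b\le2/L$. Let
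\[
\cS=\{S\subset[N]:|S\cap I_b|=m_b\text{ for all }b\},\qquad
\Omega_T=\{y\in\mathbb S_T^+:\|y\|_\infty\le M/\sqrt k\}.
\]
A uniform point of $\mathbb S_T^+$ has the law of $(|g_j|/|g|)_{j\in T}$ for a standard Gaussian vector $g$. For large $M$, the event that all $|g_j|\le M/2$ has probability at least $2e^{-\delta k}$, and given this event $|g|^2\ge k/4$ with probability at least $1/2$. We fix such an $M$. Since $\binom{\ell_b}{m_b}\ge(e(L-2))^{m_b}/(e\sqrt{m_b})$, we have
\begin{equation}\label{eq:sizes}
|\cS|\ge(eL)^ke^{-\delta k},\qquad |\Omega_T|\ge e^{-\delta k}2^{-k}|\mathbb S^{k-1}|\ge3^{-k}|\mathbb S^{k-1}|.
\end{equation}

A \emph{state} is a quadruple $\omega=(S,T,x,y)$ with $S,T\in\cS$, $x\in\Omega_S$ and $y\in\Omega_T$. Let $\mu_0$ be the law of a state in which $S$ and $T$ are independent and uniform and, given them, $x$ and $y$ are independent and uniform. For two states $\omega,\omega'$ define the overlaps $q_x=\langle x,x'\rangle$ and $q_y=\langle y,y'\rangle$. They satisfy
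\begin{equation}\label{eq:overlap}
0\le q_x\le M^2|S\cap S'|/k,\qquad 0\le q_y\le M^2|T\cap T'|/k.
\end{equation}
The set of \emph{close} pairs is
\[
\cC=\big\{(\omega,\omega'):\max\{|S\cap S'|,|T\cap T'|\}>100k/t^2\big\}.
\]
Outside $\cC$ we have $q_x,q_y\le q_0$.

\subsection*{Weights}
The functions
\[
f_1(u)=\frac{\one\{t\le u\le t+\eta\}}{w},\qquad f_0(u)=\frac{\one\{u<t\}}{\Phi(t)}
\]
have mean one under the standard normal law. The payoffs split into $2n$ independent \emph{blocks}. The block $\beta=(A,b)$ consists of the rows of $A$ indexed by $I_b$, and the block $\beta=(B,b)$ of the columns of $B$ indexed by $I_b$. For $\beta=(A,b)$ put
\begin{align*}
F^\beta_\omega&=\prod_{i\in I_b\cap S}f_1\big((Ay)_i\big)\prod_{i\in I_b\setminus S}f_0\big((Ay)_i\big),\\
K_\beta(\omega,\omega')&=\Phi(t)^{-\ell_b}\,\kappa(q_y)^{|S\cap S'\cap I_b|},
\end{align*}
where
\[
\kappa(q)=\min\Big\{\frac1w,\ \frac{2}{\sqrt{1-q^2}}\exp\Big(\frac{t^2q}{1+q}\Big)\Big\}.
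\]
For $\beta=(B,b)$ use the same formulas with $(T,x,B^T)$ in place of $(S,y,A)$. Note that $\E F_\omega^\beta=1$ and $K_\beta\ge1$. Finally, set
\[
F_\omega=\prod_\beta F^\beta_\omega,\qquad Y=\int F_\omega\,d\mu_0(\omega).
\]

\section{Outline of proofs and auxiliary results}\label{sec:outline}

For $|S|=|T|=k$, let $\cE_A(S,T)$ be the event that for some $y\in\mathbb S_T^+$ every $i\in S$ maximizes $(Ay)_i$. Define $\cE_B(S,T)$ symmetrically. Almost surely,
\begin{equation}\label{eq:Zsum}
Z_{N,k}=\sum_{|S|=|T|=k}\one_{\cE_A(S,T)}\one_{\cE_B(S,T)}.
\end{equation}
The upper bounds rest on the following form of the Kac--Rice formula, which for $\Xi\equiv1$ is the formula of \cite{McL,MB}. It is proved in Section \ref{sec:KR}.

\begin{lem}\label{lem:KR}
Let $|S|=|T|=k\ge2$. For measurable $\Xi\ge0$,
\begin{equation}\label{eq:KR}
\E\big\{\Xi(A)\one_{\cE_A(S,T)}\big\}=\int_{\mathbb S_T^+}dy\int_\R ds\,\varphi(s)^k\Phi(s)^{N-k}\,\E\big\{J_y\,\Xi\big(uy^T+G(I-yy^T)\big)\big\}.
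\end{equation}
Here $G$ is a copy of $A$, $u_i=s$ for $i\in S$, and the other $u_i$ are independent standard normal variables conditioned to be less than $s$, independent of $G$. The factor $J_y$ is a function of $G$ with the law of $\sqrt k\,\chi_1\cdots\chi_{k-1}$. Moreover, under \eqref{eq:standing},
\begin{equation}\label{eq:upper}
\E Z_{N,k}\le(\pi\log L)^ke^{\delta k}.
\end{equation}
\end{lem}

For the lower bounds we work with $Y$. If $F_\omega>0$, then $\omega$ is an equilibrium up to an error $\eta$ and up to the normalization of $x$ and $y$. Thus $Y$ is a Kac--Rice integral in which the delta functions have been given width $\eta$ and the Jacobian has been left out. It has mean one, and our aim is to show that it is rarely much smaller.

The first ingredient is the second moment estimate for close pairs, proved in Section \ref{sec:pairs}. It can afford to lose a factor $C^k$, because the equilibria we count number about $(\log L)^k$ and $L$ is large.

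\begin{lem}\label{lem:pairs}
For all $\omega,\omega'$ and $\beta$, $\E\{F^\beta_\omega F^\beta_{\omega'}\}\le K_\beta(\omega,\omega')$. Moreover,
\[
\iint_{\cC}\prod_\beta K_\beta\,d\mu_0\,d\mu_0\le e^{-5k}.
\]
\end{lem}

The second ingredient, proved in Section \ref{sec:block}, describes the effect of one new block on a measure that gives little mass to close pairs. For a probability measure $\mu$ on states put
\[
c_{(A,b)}(\mu)=\mu^{\otimes2}\{S\cap S'\cap I_b\ne\emptyset\},\qquad c_{(B,b)}(\mu)=\mu^{\otimes2}\{T\cap T'\cap I_b\ne\emptyset\}.
\]

\begin{lem}\label{lem:block}
Let $\beta$ be a block and let $\mu$ be a deterministic probability measure on states with
\begin{equation}\label{eq:spread}
\iint_\cC K_\beta\,d\mu\,d\mu\le e^{-2k}.
\end{equation}
Put $X=\int F^\beta_\omega\,d\mu$. There is an event $\cG$, depending only on the block $\beta$, on which $X>0$, such that $\xi=(\log X)_-\one_\cG$ satisfies
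\[
\P\{\cG^c\}\le Ck^{-3},\qquad \E\xi\le C\big(c_\beta(\mu)+t^{-2}\big)^{1/2},\qquad\E\xi^2\le C.
\]
\end{lem}

The two lemmas support each other. As long as the revealed blocks have not reduced the total weight by more than $e^{-k}$, Lemma \ref{lem:pairs} supplies \eqref{eq:spread}. As long as \eqref{eq:spread} holds, Lemma \ref{lem:block} shows that the next block reduces the weight very little. In Section \ref{sec:martingale} we deduce the following.

\begin{prop}\label{prop:Y}
W.h.p., $Y\ge e^{-\delta k}$ and the probability measure $d\mu_*=Y^{-1}F_\omega\,d\mu_0$ satisfies $\mu_*^{\otimes2}(\cC)\le e^{-2k}$.
\end{prop}

It remains to pass to exact equilibria and to restore the Jacobian. Write $s_{\min}$ for the least singular value. Call a state \emph{regular} if $F_\omega>0$,
\begin{equation}\label{eq:regular}
\begin{gathered}
\min_{j\in T}y_j\ge\eta^{1/4},\qquad\max_{i\notin S}(Ay)_i\le t-\eta^{1/4},\\
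s_{\min}(A_{S,T})\ge\eta^{1/2},\qquad|\det A_{S,T}|\ge\eta\sqrt{(k-1)!},
\end{gathered}
\end{equation}
and the same four conditions hold with $(T,S,x,B^T)$ in place of $(S,T,y,A)$. The last lemma is proved in Section \ref{sec:convert}.

\begin{lem}\label{lem:convert}
W.h.p.\ the following hold.
\begin{enumerate}
\item The integral of $F_\omega\,d\mu_0$ over the states that are not regular is at most $e^{-2\delta k}$.
\item For each regular state there are $x^*,y^*$, with supports $S$ and $T$ and within distance $\sqrt{k\eta}$ of $x$ and $y$, that are positive multiples of the strategies of a Nash equilibrium.
\item For each measurable set $U$ of regular states, the number of different pairs $(S,T)$ occurring in $U$ is at least $(\pi\log L)^ke^{-85\delta k}\int_UF_\omega\,d\mu_0$.
\end{enumerate}
\end{lem}

\subsection*{Two standard Gaussian inequalities}
We use hypercontractivity \cite[Theorem 5.10]{Janson}: if $V$ lies in the $j$-th Wiener chaos and $p\ge2$, then $\|V\|_p\le(p-1)^{j/2}\|V\|_2$. We also use Slepian's inequality \cite{Slep}: among centered Gaussian vectors with unit variances, the probability that all coordinates lie below a given level is non-decreasing in the covariances.

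\section{Proof of Lemma \ref{lem:KR}}\label{sec:KR}

Consider the Gaussian field $(y,s)\mapsto A_{S,T}y-s\one$ from $\mathbb S_T^+\times\R$ to $\R^k$. Almost surely it has at most one zero, and $\cE_A(S,T)$ occurs exactly when it has a zero with $(Ay)_i<s$ for all $i\notin S$. For fixed $y$, the vector $Ay$ is standard normal and independent of $A(I-yy^T)$. In particular the field has density $\varphi(s)^k$ at zero.

Let the columns of $O_y$ be an orthonormal basis of the orthogonal complement of $y$ in $\R^T$. The Jacobian of the field is $|\det[A_{S,T}O_y,\one]|$, which becomes $J_y=|\det[G_{S,T}O_y,\one]|$ when $A=uy^T+G(I-yy^T)$. The matrix $G_{S,T}O_y$ is a $k\times(k-1)$ standard Gaussian matrix, so $J_y$ has the stated law. Now \eqref{eq:KR} is the weighted Kac--Rice formula \cite[Theorem 6.4]{AW}, extended from continuous to measurable weights by a monotone class argument.

Since $|\mathbb S^{k-1}|\prod_{j<k}\E\chi_j=2(2\pi)^{(k-1)/2}$, the case $\Xi\equiv1$ gives
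\[
\P\{\cE_A(S,T)\}=2^{1-k}\sqrt k\,(2\pi)^{(k-1)/2}\int\varphi(s)^k\Phi(s)^{N-k}ds.
\]
The integral is at most $(\sup_s\varphi(s)\Phi(s)^{L-1})^{k-1}$. We claim that for large $L$ the supremum is at most $(t+2)/(e(L-1))$. For $1\le s\le t+1$, use $\varphi(s)\le(t+2)(1-\Phi(s))$ and $z(1-z)^{L-1}\le1/(e(L-1))$. For $s<1$ the function is at most $\Phi(1)^{L-1}$, and for $s>t+1$ it is at most $e^{-t}\varphi(t)\le2te^{-t}/L$. This proves the claim. By \eqref{eq:Zsum}, the independence of $A$ and $B$, and $\binom Nk\le(eL)^k$,
\[
\E Z_{N,k}\le e^{o(k)}\Big(\frac\pi2(t+2)^2\frac{L^2}{(L-1)^2}\Big)^k.
\]
This implies \eqref{eq:upper} when $L_0$ is large. \qed

\section{Proof of Lemma \ref{lem:pairs}}\label{sec:pairs}

Let $U,U'$ be standard normal variables with correlation $q\in[0,1]$. For $q<1$ their joint density on $[t,\infty)^2$ is at most $(2\pi)^{-1}(1-q^2)^{-1/2}e^{-t^2/(1+q)}$. Using the last relation in \eqref{eq:t}, together with $f_1\le1/w$ and $f_0\le1/\Phi(t)$, we obtain
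\begin{equation}\label{eq:rows}
\E\{f_1(U)f_1(U')\}\le\kappa(q),\qquad\E\{f_a(U)f_0(U')\}\le1/\Phi(t)\quad(a=0,1).
\end{equation}
Multiplying over the rows of a block gives the first assertion.

Write $|S\cap S'|=\rho k$ and $|T\cap T'|=\rho'k$. As $\Phi(t)^{-N}\le4^k$,
\begin{equation}\label{eq:prodK}
\prod_\beta K_\beta\le16^k\,\kappa(q_y)^{\rho k}\,\kappa(q_x)^{\rho'k}.
\end{equation}
We first integrate over $y,y'$ with the supports fixed. Put $\theta(z)=\min\{1/2,M^2z\}$, so that $q_y/(1+q_y)\le\theta(\rho')$ by \eqref{eq:overlap}. Bounding up to three of the factors $\kappa(q_y)$ by $1/w$, we get
\[
\kappa(q_y)^{\rho k}\le w^{-3}\,2^k\,(1-q_y^2)^{-(k-3)/2}\,e^{t^2\theta(\rho')\rho k}.
\]
Given $y'$, there is a unit vector $v\in\R^T$ with $0\le q_y\le\langle y,v\rangle$ for all $y\in\Omega_T$. By \eqref{eq:sizes}, the law of $y$ is at most $3^k$ times the uniform law on the unit sphere of $\R^T$. Under the latter, $\langle y,v\rangle$ has density at most $\sqrt k(1-q^2)^{(k-3)/2}$ at $q$. Hence the mean of $\kappa(q_y)^{\rho k}$ is at most
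\begin{equation}\label{eq:meankappa}
2\sqrt k\,w^{-3}\,6^k\,e^{t^2\theta(\rho')\rho k}.
\end{equation}
The same bound holds for $\kappa(q_x)^{\rho'k}$, with $\rho$ and $\rho'$ exchanged.

Next we sum over the supports. Any $s$ given elements all belong to $S$ with probability at most $(2/L)^s$. Also $1/L\le t^{-1}e^{-t^2/2}$ by \eqref{eq:t}. Therefore
\begin{equation}\label{eq:supports}
\mu_0^{\otimes2}\{|S\cap S'|=\rho k\}\le2^k(2/L)^{\rho k}\le4^k\big(t^{-1}e^{-t^2/2}\big)^{\rho k},
\end{equation}
and likewise for the independent variable $|T\cap T'|$. Note that $w^{-6}\le e^{6k+o(k)}$ and $96^2<e^{10}$. Combining \eqref{eq:prodK}--\eqref{eq:supports}, we find that the pairs with given $(\rho,\rho')$ contribute at most $\exp\{k(16-\Gamma(\rho,\rho')-\Gamma(\rho',\rho))\}$, where
\[
\Gamma(\rho,\rho')=\rho\Big(\log t+t^2\big(\tfrac12-\theta(\rho')\big)\Big)\ge0.
\]
By symmetry assume that $\rho\ge\rho'$. For a close pair we then have $\rho>100/t^2$. If $\rho'\le1/(4M^2)$, then $\Gamma(\rho,\rho')\ge\rho t^2/4>25$. Otherwise $\rho>1/(4M^2)$ and $\Gamma(\rho,\rho')\ge(\log t)/(4M^2)\ge25$, provided $L_0$ is large. Summing over the $(k+1)^2$ values of $(\rho,\rho')$ completes the proof. \qed

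\section{Proof of Lemma \ref{lem:block}}\label{sec:block}

By symmetry we may take $\beta=(A,b)$. Write $G$ for the $\ell_b\times N$ matrix of this block, and $q=q_y$. Then $F^\beta_\omega=g_\omega(Gy)$ for a bounded function $g_\omega$ on $\R^{\ell_b}$. Since $K_\beta\ge1$, \eqref{eq:spread} implies that $\mu^{\otimes2}(\cC)\le e^{-2k}$. We use repeatedly that
\begin{equation}\label{eq:smallq}
\Phi(t)^{-\ell_b}\kappa(z)^{m_b}\le4^{3m}\big(3e^{t^2z}\big)^{2m}\le C\qquad\text{for }0\le z\le480q_0,
\end{equation}
which holds once $L_0$ is so large that $480q_0\le1/2$.

A variance bound will show that $X$ is usually close to one. To control its lower tail we compare it with its conditional mean given the projection of $G$ on about $\sqrt k$ directions. Behind this comparison is the principle, going back to Sudakov and to Diaconis and Freedman \cite{DF}, that a random projection of a measure with small overlaps is nearly Gaussian. We need it for the density at a single point.

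\subsection{The variance}
Consider a pair outside $\cC$. If $S\cap S'\cap I_b\neq\emptyset$, then $\E\{F^\beta_\omega F^\beta_{\omega'}\}\le C$ by \eqref{eq:smallq}. Suppose that $S\cap S'\cap I_b=\emptyset$. At most $4m$ rows of the block lie in $S\cup S'$, and by \eqref{eq:rows} each contributes a factor at most $1/\Phi(t)$. Since $q\le q_0\le1/3$, each of the other rows contributes
\[
\frac{\P\{U<t,U'<t\}}{\Phi(t)^2}\le1+4\P\{U+U'\ge2t\}\le1+4e^{-3t^2/4}.
\]
There are at most $3mL\le18mte^{t^2/2}$ such rows, so $\E\{F^\beta_\omega F^\beta_{\omega'}\}\le1+Ct^{-2}$. Close pairs contribute at most $e^{-2k}$ to $\E X^2$, by \eqref{eq:spread}. Hence
\begin{equation}\label{eq:var}
\E X=1,\qquad\operatorname{Var}X\le C\big(c_\beta(\mu)+t^{-2}\big).
\end{equation}

\subsection{The principal directions}
Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $\int yy^Td\mu$, which sum to one. Let $P$ be the orthogonal projection on the first $d=\lceil\sqrt k\rceil$ eigenvectors. Put $q_P=\langle Py,Py'\rangle$ and $q_\perp=q-q_P$. Then
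\begin{equation}\label{eq:perp}
\iint q_\perp^2\,d\mu\,d\mu=\sum_{j>d}\lambda_j^2\le\frac1d.
\end{equation}

We claim that the set $H=\{\omega:|Py|^2\le4q_0\}$ has $\mu(H)\ge1/2$. Suppose not, and cover the unit ball of the range of $P$ by $(Ct^2)^d=e^{o(k)}$ sets of diameter at most $q_0$. For one of these sets, the states outside $H$ with $Py$ in that set have measure at least $e^{-o(k)}$. Let $\nu$ be $\mu$ conditioned on these states. Any two of them have $q_P\ge3q_0$, and
\[
\iint q_\perp\,d\nu\,d\nu=\Big|\int(I-P)y\,d\nu\Big|^2\ge0.
\]
Thus $\iint q\,d\nu\,d\nu\ge3q_0$. On the other hand $\nu^{\otimes2}(\cC)\le e^{-k}$, so this integral is at most $q_0+e^{-k}<3q_0$. The claim follows.

Let $\mu_H=\mu(\,\cdot\mid H)$, and define
\[
X_H=\int F^\beta_\omega\,d\mu_H,\qquad\bar X=\E\{X_H\mid GP\}.
\]
Then $X\ge X_H/2$ and $\mu_H^{\otimes2}\le4\mu^{\otimes2}$.

\subsection{Negative moments of $\bar X$}
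We show that
\begin{equation}\label{eq:negative}
\E\bar X^{-60}\le C.
\end{equation}
By Jensen's inequality it suffices to prove this bound for $\E\{F^\beta_\omega\mid GP\}$, uniformly in $\omega\in H$. Put $v=|Py|^2\le4q_0$ and $\sigma^2=1-v$. Then $t^2v\le C$, and we may assume that $v\le10^{-3}$. The conditional mean is a product of independent factors, one for each row. Each is a function of $h=(GPy)_i\sim N(0,v)$.

For a row in $S$, since $w\le\eta\varphi(t)$ and $\sigma^{-2}\le1+2v$, the factor is at least
\[
\exp\Big\{\frac{t^2}2-\frac{(t+\eta+|h|)^2}{2\sigma^2}\Big\}\ge\exp\{-C-2t|h|-2h^2\}.
\]
Its moment of order $-60$ is at most $C$, by the Cauchy--Schwarz inequality and the bounds on $v$. There are at most $2m$ such rows.

For a row outside $S$ the factor is at least $\Phi(\zeta)$, where $\zeta=(t-h)/\sigma$. If $\zeta\ge0$, then $\Phi(\zeta)^{-60}\le1+C(1-\Phi(\zeta))$, and $\E\{1-\Phi(\zeta)\}=1/L$. If $\zeta<0$, then $h>t$ and $\Phi(\zeta)^{-60}\le Ce^{60\zeta^2}\le Ce^{120h^2}$. This case contributes at most $C\,\P\{h>t\}^{1/2}\le Ce^{-t^2}\le C/L$. Hence $\E\Phi(\zeta)^{-60}\le1+C/L$. There are at most $3mL$ such rows, and \eqref{eq:negative} follows.

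\subsection{Comparison of $X_H$ and $\bar X$}
Let $g_\omega=\sum_{j\ge0}g_{\omega,j}$ be the Hermite expansion in $L^2$ of the standard Gaussian measure on $\R^{\ell_b}$, and put $a_j(\omega,\omega')=\langle g_{\omega,j},g_{\omega',j}\rangle$. If $\mathbf U,\mathbf U'$ are standard Gaussian vectors with cross-covariance $zI$, then
\[
\E\{g_\omega(\mathbf U)g_{\omega'}(\mathbf U')\}=\sum_ja_j(\omega,\omega')z^j.
\]
Take $\omega'=\omega$ and $z=480q_0$. By \eqref{eq:rows}, \eqref{eq:smallq} and the Cauchy--Schwarz inequality, for all $\omega,\omega'$,
\begin{equation}\label{eq:aj}
|a_j(\omega,\omega')|\le C(480q_0)^{-j}\le Ct^{2j}.
\end{equation}

The component of $X_H$ in the $j$-th chaos is $X_j=\int g_{\omega,j}(Gy)\,d\mu_H$, and that of $V=X_H-\bar X$ is $V_j=X_j-\E\{X_j\mid GP\}$. If $G'$ is a conditionally independent copy of $G$ given $GP$, then $Gy$ and $G'y'$ have cross-covariance $q_PI$. Consequently,
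\[
\|X_j\|_2^2=\iint a_jq^j\,d\mu_H\,d\mu_H,\qquad\|V_j\|_2^2=\iint a_j(q^j-q_P^j)\,d\mu_H\,d\mu_H.
\]
Let $j_0=\lceil\log k\rceil$, and note that $t^{2j_0}=e^{o(k)}$.

For a pair in $H^2\setminus\cC$ both $|q|$ and $|q_P|$ are at most $4q_0$, so $|q^j-q_P^j|\le j(4q_0)^{j-1}|q_\perp|$. For a close pair we use $|q^j-q_P^j|\le2$. By \eqref{eq:perp}, \eqref{eq:aj} and \eqref{eq:t}, for $j\le j_0$,
\[
\|V_j\|_2^2\le Cj\,120^{-j}\,t^2d^{-1/2}+e^{-k}\le Cj\,120^{-j}k^{-1/5}+e^{-k}.
\]
Hypercontractivity now yields
\begin{equation}\label{eq:low}
\Big\|\sum_{j\le j_0}V_j\Big\|_{60}\le\sum_{j\le j_0}60^{j/2}\|V_j\|_2\le Ck^{-1/10}.
\end{equation}

For the remaining components we use
\[
\Big\|\sum_{j>j_0}V_j\Big\|_2^2\le\sum_{j>j_0}\|X_j\|_2^2=\iint\Big(\E\{F^\beta_\omega F^\beta_{\omega'}\}-\sum_{j\le j_0}a_jq^j\Big)d\mu_H\,d\mu_H.
\]
Outside $\cC$ the integrand equals $\sum_{j>j_0}a_jq^j\le C480^{-j_0}\le Ck^{-6}$. On $\cC$ it is at most $K_\beta+e^{o(k)}$. By \eqref{eq:spread},
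\begin{equation}\label{eq:high}
\Big\|\sum_{j>j_0}V_j\Big\|_2^2\le Ck^{-6}.
\end{equation}

\subsection{Conclusion}
Let $\cG=\{|V|\le2k^{-1/20},\ \bar X\ge4k^{-1/20}\}$. Markov's inequality with \eqref{eq:negative}, \eqref{eq:low} and \eqref{eq:high} gives $\P\{\cG^c\}\le Ck^{-3}$. On $\cG$ we have $X\ge X_H/2\ge\bar X/4>0$. Hence $\xi\le(\log(\bar X/4))_-$, and $\E\xi^2\le C$ by \eqref{eq:negative}. Finally, $(\log X)_-\le2|X-1|$ when $X\ge1/2$. Thus
\[
\E\xi\le2\E|X-1|+\big(\E\xi^2\big)^{1/2}\P\{X<1/2\}^{1/2}\le C(\operatorname{Var}X)^{1/2},
\]
and \eqref{eq:var} completes the proof. \qed

\section{Proof of Proposition \ref{prop:Y}}\label{sec:martingale}

We reveal the blocks in an order $\beta_1,\ldots,\beta_{2n}$, first those of $A$ and then those of $B$. The choice of $\beta_{j+1}$, specified below, depends only on the $\sigma$-field $\mathcal F_j$ generated by the first $j$ revealed blocks. Given $\mathcal F_j$, the other blocks therefore keep their original law. Define
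\begin{align*}
Y_j&=\int\prod_{i\le j}F_\omega^{\beta_i}\,d\mu_0,\qquad d\mu_j=Y_j^{-1}\prod_{i\le j}F^{\beta_i}_\omega\,d\mu_0\quad(\text{if }Y_j>0),\\
W_j&=\iint_\cC\prod_{i\le j}F^{\beta_i}_\omega F^{\beta_i}_{\omega'}\prod_{\beta\notin\{\beta_1,\ldots,\beta_j\}}K_\beta\,d\mu_0\,d\mu_0.
\end{align*}
By Lemma \ref{lem:pairs}, $W_j$ is a non-negative supermartingale with $W_0\le e^{-5k}$. The maximal inequality gives
\begin{equation}\label{eq:doob}
\P\Big\{\max_jW_j>e^{-4k}\Big\}\le e^{-k}.
\end{equation}

Let $\tau$ be the first $j$ with $Y_j<e^{-k}$ or $W_j>e^{-4k}$, and put $\tau=2n$ if there is none. Let $j<\tau$. As all $K_\beta\ge1$, every unrevealed block $\beta$ satisfies
\[
\mu_j^{\otimes2}(\cC)\le\iint_\cC K_\beta\,d\mu_j\,d\mu_j\le W_j/Y_j^2\le e^{-2k}.
\]
In particular,
\[
\sum_bc_{(A,b)}(\mu_j)\le\iint|S\cap S'|\,d\mu_j\,d\mu_j\le101k/t^2,
\]
and the same holds for $B$. We choose $\beta_{j+1}$ to minimize $c_\beta(\mu_j)$ among the unrevealed blocks of the current matrix. If there are $i$ such blocks, the minimum is at most $101k/(it^2)$. From time $\tau$ on we use a fixed order.

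For $j<\tau$ apply Lemma \ref{lem:block}, conditionally on $\mathcal F_j$, to $\mu_j$ and $\beta_{j+1}$. The variable $X$ is then $Y_{j+1}/Y_j$. Denote the resulting event and variable by $\cG_{j+1}$ and $\xi_{j+1}$, and put $\xi_{j+1}=0$ for $j\ge\tau$. With probability $1-O(k^{-2})$, all the events $\cG_1,\ldots,\cG_\tau$ occur. Moreover,
\[
\sum_j\E\{\xi_{j+1}\mid\mathcal F_j\}\le2C\sum_{i=1}^n\Big(\frac{101k}{it^2}+\frac1{t^2}\Big)^{1/2}\le\frac{Ck}t\le\frac{\delta k}2,
\]
where the last step holds for large $L_0$, because $C$ does not depend on $L$. The martingale with increments $\xi_{j+1}-\E\{\xi_{j+1}\mid\mathcal F_j\}$ has variance at most $Ck$. Hence w.h.p.\ $\sum_j\xi_j\le\delta k$, and so $Y_\tau\ge e^{-\delta k}$.

Together with \eqref{eq:doob}, this shows that w.h.p.\ neither stopping condition holds at time $\tau$. Then $\tau=2n$, $Y=Y_{2n}\ge e^{-\delta k}$, and $\mu_*^{\otimes2}(\cC)=W_{2n}/Y^2\le e^{-2k}$. \qed

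\section{Proof of Lemma \ref{lem:convert}}\label{sec:convert}

\subsection{Proof of part (1)}
Let $\mathbb Q$ be the law of $(\omega,A,B)$ with density $F_\omega$ relative to $\mu_0\otimes\P$. The mean of the integral in part (1) is the $\mathbb Q$-probability that $\omega$ is not regular. By Markov's inequality and symmetry, it suffices to show that each condition in \eqref{eq:regular} fails with $\mathbb Q$-probability at most $e^{-4\delta k+o(k)}$.

Under $\mathbb Q$ the state has law $\mu_0$. Given the state, the coordinates of $u=Ay$ are independent standard normal variables, conditioned to lie in $[t,t+\eta]$ for $i\in S$ and below $t$ otherwise. The matrix $A(I-yy^T)$ is independent of $u$ and has its original law.

By \eqref{eq:sizes}, the first condition fails with probability at most $2k^{3/2}e^{\delta k}\eta^{1/4}=e^{-4\delta k+o(k)}$. The second fails with probability at most $N\eta^{1/4}$.

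For the other two, note that $A_{S,T}$ has the same singular values as $[u_S,G']$, where $G'=A_{S,T}O_y$ is a $k\times(k-1)$ standard Gaussian matrix independent of $u_S$. Also $|u_S|\ge1$. The least singular value of a $k\times k$ matrix is at least $k^{-1/2}$ times the least distance from a column to the span of the others. For a column of $G'$ this distance is below $a$ with probability at most $a$. For the column $u_S$ the probability is at most $2\sqrt k\,a$, because the normal to the span of $G'$ is uniformly distributed. Thus the third condition fails with probability at most $3k^{3/2}\eta^{1/2}$.

Lastly, $|\det A_{S,T}|$ has the law of $|u_S|\chi_1\cdots\chi_{k-1}$, and $\E(\chi_j/\sqrt j)^{-1/2}=1+O(1/j)$. By Markov's inequality, the fourth condition fails with probability at most $k^{O(1)}\eta^{1/2}$. \qed

\subsection{Proof of part (2)}
W.h.p.\ the Frobenius norms of $A$ and $B$ are at most $2N$. Let $y^*$ equal $tA_{S,T}^{-1}\one$ on $T$ and zero elsewhere. Since $A_{S,T}y\in[t,t+\eta]^k$, we have $|y^*-y|\le\sqrt k\,\eta/\eta^{1/2}=\sqrt{k\eta}$. As $2N\sqrt{k\eta}<\eta^{1/4}$, the first two conditions in \eqref{eq:regular} show that $y^*$ is positive on $T$ and that $(Ay^*)_i<t$ for $i\notin S$. For $i\in S$ we have $(Ay^*)_i=t$. Define $x^*$ in the same way from $B^T$. After normalization, $(x^*,y^*)$ satisfies \eqref{eq:nash}. \qed

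\subsection{Proof of part (3)}
Fix a pair $(S,T)$ occurring in $U$, and let $D=\{y\in\Omega_T:A_{S,T}y\in[t,t+\eta]^k\}$. The set
\[
\big\{ay:\ y\in D,\ 1\le a\le1+\eta/(k(t+1))\big\}\subset\R^T
\]
has volume at least $|D|\eta/(k(t+1))$, and $A_{S,T}$ maps it into $[t,t+\eta+\eta/k]^k$. Therefore $|D|\le ek(t+1)\eta^{k-1}/|\det A_{S,T}|$. Arguing likewise for $x$ and using \eqref{eq:regular}, we see that the pair contributes at most $Q^{-2}$ to $\int_UF_\omega\,d\mu_0$, where
\[
Q=\frac{|\cS|\,|\Omega_T|\,w^k\,\Phi(t)^{N-k}\,\eta\sqrt{(k-1)!}}{ek(t+1)\eta^{k-1}}.
\]
We have $|\mathbb S^{k-1}|\sqrt{(k-1)!}=(2\pi)^{k/2}e^{o(k)}$ and $\Phi(t)^{N-k}=(1-1/L)^{(L-1)k}\ge e^{-k}$. With \eqref{eq:t} and \eqref{eq:sizes} this gives
\[
Q\ge e^{-2\delta k-o(k)}\,\eta^2\Big(eL\cdot\frac{\sqrt{2\pi}}2\cdot\frac tL\cdot\frac1e\Big)^k=e^{-42\delta k-o(k)}\Big(\frac{\pi t^2}2\Big)^{k/2}.
\]
For large $L_0$, it follows that $Q^2\ge(\pi\log L)^ke^{-85\delta k}$. \qed

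\section{Proofs of Theorems \ref{thm:main} and \ref{thm:sparse}}\label{sec:main}

\subsection{Proof of Theorem \ref{thm:sparse}}
We may assume that $\epsilon\le1$. Take $\delta=\epsilon/100$ and $\alpha_0=1/L_0(\delta)$. By \eqref{eq:upper} and Markov's inequality, w.h.p.\ $Z_{N,k}\le(\pi\log L)^ke^{2\delta k}$.

By Proposition \ref{prop:Y} and part (1) of Lemma \ref{lem:convert}, w.h.p.\ the regular states carry weight at least $Y/2\ge e^{-\delta k}/2$. Different pairs of supports give different equilibria. Parts (2) and (3) of that lemma therefore show that w.h.p.
\[
Z_{N,k}\ge(\pi\log L)^ke^{-87\delta k}.
\]
This also bounds $\E Z_{N,k}$ from below, and \eqref{eq:upper} bounds it from above. \qed

\subsection{Proof of Theorem \ref{thm:main}}
Take $\delta=1/100$. Fix $\alpha\le1/L_0$ with $\pi\log(1/\alpha)\ge e^2$, and let $k=\lfloor\alpha N\rfloor$. For $r=2$, Theorem \ref{thm:sparse} gives the result with $c=\alpha/2$.

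Let $r\ge3$, and let players $3,\ldots,r$ use their first pure strategies. Players $1$ and $2$ then face a Gaussian game $(A,B)$. If they play $(x,y)$ and player $p\ge3$ alone switches to strategy $i$, that player receives $x^TD^{p,i}y$. The $D^{p,i}$ are standard Gaussian matrices, independent of each other and of $(A,B)$. Put $s=3\sqrt{\log N}$ and
\[
U_p'=\{\omega:x^TD^{p,1}y\ge s+1\},\qquad U_p=\{\omega\in U_p':x^TD^{p,i}y\le s\text{ for all }i\ge2\}.
\]

We claim that if $\nu$ is a probability measure on states, independent of the matrices $(D^{p,i})_i$ and satisfying $\nu^{\otimes2}(\cC)\le e^{-k}$, then w.h.p.\ $\nu(U_p)\ge N^{-20}/2$. Sample $N^{10}$ states independently from $\nu$. W.h.p.\ no two of them are close. The corresponding standard normal variables $x^TD^{p,1}y$ then have covariances $q_xq_y\le1/2$. By Slepian's inequality, their maximum stochastically dominates $(g_0+\max_{i\le N^{10}}g_i)/\sqrt2$, where the $g_i$ are i.i.d.\ standard normal. The latter variable is $(1+o(1))\sqrt{10\log N}$ w.h.p., so w.h.p.\ some sample lies in $U'_p$. But given $\nu(U_p')<N^{-20}$, this has probability at most $N^{-10}$. Hence w.h.p.\ $\nu(U'_p)\ge N^{-20}$. Given $D^{p,1}$, the mean of $\nu(U_p^c\mid U_p')$ is at most $Ne^{-s^2/2}=o(1)$. This proves the claim.

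Let $\nu_2$ be $\mu_*$ conditioned on the regular states. W.h.p.\ these have $\mu_*$-measure at least $1/2$, so that $\nu_2^{\otimes2}(\cC)\le4e^{-2k}$. For $p=3,\ldots,r$ in turn, apply the claim to $\nu_{p-1}$ and put $\nu_p=\nu_{p-1}(\,\cdot\mid U_p)$. Each step multiplies the mass of $\cC$ by at most $4N^{40}$, so the hypothesis of the claim continues to hold. We conclude that w.h.p.\ the set $U$ of regular states in $\bigcap_pU_p$ satisfies
\[
\int_UF_\omega\,d\mu_0\ge e^{-\delta k-o(k)}.
\]

W.h.p.\ all the $D^{p,i}$ have Frobenius norm at most $2N$. Replacing $(x,y)$ by the pair $(x^*,y^*)$ of Lemma \ref{lem:convert} then changes each $x^TD^{p,i}y$ by $o(1)$. So for $\omega\in U$ the first strategy is a best response for every player $p\ge3$, and we obtain an equilibrium of the $r$-player game. By part (3) of Lemma \ref{lem:convert}, there are at least $e^k\ge e^{\alpha N/2}$ different ones. \qed

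\section{Proof of Theorem \ref{thm:gap}}\label{sec:gap}

We show that $\E Z_N$ is dominated by games in which the row sums of $A$ are atypically small. The vector $R=A\one/\sqrt N$ is standard normal. For $\gamma>0$, the event
\[
\mathcal R=\{|R|^2\ge(1-\gamma)N\}
\]
therefore holds w.h.p. By Markov's inequality it suffices to find $\gamma,c''>0$ such that, for large $N$,
\begin{equation}\label{eq:goal}
\E\{Z_N\one_{\mathcal R}\}\le e^{-c''N}\E Z_N.
\end{equation}

By Theorem \ref{thm:main}, $\E Z_N\ge e^{cN}/2$. Since $Z_{N,k}\le\binom Nk^2$, there is $\alpha_1>0$ such that the values of $k$ with $k/N\notin[\alpha_1,1-\alpha_1]$ contribute at most $e^{cN/2}$ in total. In view of \eqref{eq:Zsum} and the independence of $A$ and $B$, it remains to show that $\P\{\mathcal R\mid\cE_A(S,T)\}$ is exponentially small, uniformly for $|S|=|T|=k$ with $\alpha=k/N\in[\alpha_1,1-\alpha_1]$. Constants below depend only on $\alpha_1$.

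We use \eqref{eq:KR}. Given $\cE_A(S,T)$, the vector $y$ is uniform on $\mathbb S_T^+$, and $s$ is independent of $y$ with density proportional to $e^{N\Psi(s)}$, where
\[
\Psi(s)=-\frac{\alpha s^2}2+(1-\alpha)\log\Phi(s).
\]
We have $-1\le\Psi''\le-\alpha$. The maximizer $s_\alpha$ of $\Psi$ is bounded uniformly in $\alpha$ and solves
\[
\alpha s_\alpha=(1-\alpha)\varphi(s_\alpha)/\Phi(s_\alpha).
\]
For fixed $\gamma'>0$, the event $|s-s_\alpha|>\gamma'$ thus has exponentially small probability. So does the event $\langle y,\one\rangle^2<k/4$, by the Gaussian representation of $y$ and the fact that $(\E|g_1|)^2=2/\pi>1/4$.

Fix $(y,s)$ outside these two events, and put $\vartheta=\langle y,\one\rangle/\sqrt N$. Then $\vartheta^2\ge\alpha/4$. For the matrix $uy^T+G(I-yy^T)$ in \eqref{eq:KR},
\[
R=\vartheta u+\sqrt{1-\vartheta^2}\,g,
\]
where $g$ is a standard normal vector independent of $u$. Hence $\E|R|^2/N=1-\vartheta^2(1-v_\alpha(s))$, with
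\[
v_\alpha(s)=\frac{\E|u|^2}N=\alpha s^2+(1-\alpha)\Big(1-\frac{s\varphi(s)}{\Phi(s)}\Big).
\]
The equation for $s_\alpha$ gives $v_\alpha(s_\alpha)=1-\alpha$. By uniform continuity we can choose $\gamma'$ so that $v_\alpha(s)\le1-\alpha/2$ whenever $|s-s_\alpha|\le\gamma'$. Then $\E|R|^2/N\le1-\alpha_1^2/8$.

Take $\gamma=\alpha_1^2/16$. The coordinates of $R$ are independent and uniformly sub-Gaussian, so Bernstein's inequality shows that $\mathcal R$ has exponentially small probability for this matrix. The weight $J_y$ in \eqref{eq:KR} does not change this conclusion. Indeed,
\[
\frac{\E\{J_y\one_{\mathcal R}\}}{\E J_y}\le\Big(\frac{\E J_y^2}{(\E J_y)^2}\Big)^{1/2}\P\{\mathcal R\}^{1/2},
\qquad
\frac{\E J_y^2}{(\E J_y)^2}=\prod_{j<k}\frac{j}{(\E\chi_j)^2}=k^{O(1)}.
\]
This proves \eqref{eq:goal} and the theorem. \qed

\end{document}
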